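# Five-dimensional vacuum extremal horizons with only one rotational symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct smooth solutions of the vacuum extremal horizon equation on $S^3$ whose isometry group is one-dimensional. Equivalently, these are closed $2$-quasi-Einstein three-manifolds with $\lambda=0$. Hence the intrinsic rigidity theorem of Dunajski and Lucietti is sharp in five spacetime dimensions, and the Kunduri–Lucietti classification does not extend to horizons without $U(1)^2$ symmetry. We also prove that a second Killing field does exist when the first generates a circle action with two large weights.

## 1. Introduction

A closed Riemannian manifold $(M^d,g)$ with a vector field $X$ is *$m$-quasi-Einstein* if $\operatorname{Ric}+\frac12\mathcal L_Xg-\frac1mX^\flat\otimes X^\flat=\lambda g$ for a constant $\lambda$. The case that motivates the non-gradient theory is $m=2$, $\lambda=0$:

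$$\operatorname{Ric}=\tfrac12X^\flat\otimes X^\flat-\tfrac12\mathcal L_Xg. \tag{1}$$

Every cross-section of a vacuum extremal Killing horizon satisfies (1). Conversely, each solution defines a Ricci-flat *near-horizon geometry*

$$\tfrac12(|X|^2-\operatorname{div}X)\,r^2du^2+2\,du\,dr+2rX^\flat du+g$$

on $\mathbb R^2\times M$; see [KL3]. A basic question is how much symmetry these equations force.

**Known results.**

- Dunajski and Lucietti [DL] proved that a closed solution of (1) with $X\not\equiv0$ has a nonzero Killing field $K=\Gamma X+\nabla\Gamma$, where $\Gamma>0$ and $K\Gamma=0$. Moreover, $\Delta_g\Gamma-|K|^2/\Gamma$ is a negative constant. For $d=2$ this gives uniqueness of the extremal Kerr horizon.
- Colling and Dunajski [CD] obtained a Killing field on non-gradient solutions for all $m\notin(2-d,2)$. De Carvalho and Costa-Filho [CC] gave criteria for $X$ itself to be Killing, and proved $X=0$ when $m\le-2$ and $\lambda\le0$.
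- For $d=3$, Kunduri and Lucietti [KL1] classified the non-toroidal solutions of (1) *assuming* $U(1)^2$ symmetry; see also [HI]. Their list contains the horizons of the extremal Myers–Perry, Kaluza–Klein and black ring solutions.

What separates [DL] from a complete five-dimensional classification is therefore a second Killing field. One has been derived in theories with matter under extra hypotheses, such as a constant nonzero co-rotating electric field [CL] or supersymmetry [Ka]. All previously known rotating five-dimensional solutions have one [CL, §3.2]. In higher dimensions there are horizons with a single Killing field, built on Kähler–Einstein manifolds without continuous symmetries [KL2], but that mechanism is unavailable for $d=3$.

We show that the second Killing field need not exist.

**Theorem A.** *For each $n\in\{2,3,\dots,10\}$ there is a smooth non-gradient solution $(g,X)$ of (1) on $S^3\subset\mathbb C^2$, invariant under the circle action*

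$$e^{i\theta}\cdot(w_1,w_2)=(e^{i\theta}w_1,e^{in\theta}w_2),$$

*such that every Killing field of $g$ is a constant multiple of the generator of this action.*

These nine metrics are pairwise non-homothetic, since $n$ is the order of the exceptional isotropy group. None appears in [KL1]. Dividing by $\mathbb Z_p\subset S^1$, with $p$ coprime to $n$, gives solutions with one-dimensional isometry group on infinitely many lens spaces.

The presence of a small weight is not an accident.

**Theorem B.** *There is a universal constant $N$ with the following property. Let $(g,X)$ solve (1) on $S^3$, and suppose its Dunajski–Lucietti field $K$ generates a circle action with coprime weights $n_-,n_+\ge N$. Then $(g,X)$ is $U(1)^2$-invariant.*

**Idea of the proof of Theorem A.** Reduction along $K$ gives an elliptic system on a teardrop orbifold. The system is invariant under $\log|K|\mapsto-\log|K|$, which is the electric–magnetic duality of Kaluza–Klein theory. We look for solutions invariant under this duality composed with a half-turn of the teardrop. Only one solution in this class is axisymmetric. Its Leray–Schauder index changes as the dilaton coupling increases from zero to the Kaluza–Klein value. An a priori estimate, which is the main step, then forces a second solution.

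The solutions are not explicit, and we do not claim that they extend to asymptotically flat black holes. The bound $n\le10$ is used only in Lemma 5 and is not claimed to be optimal.

## 2. The reduced system

Let $\mathcal C=\mathbb R\times(\mathbb R/2\pi\mathbb Z)$, with coordinates $(t,\varphi)$ and flat metric $g_c$. Unless otherwise indicated, $\nabla$, $\Delta$ and $\int$ refer to $(\mathcal C,g_c)$. Put $D=\partial_t-i\partial_\varphi$ and $\bar D=\partial_t+i\partial_\varphi$. For a real function $f$, write $\bar f(t)$ for its mean over the circle $\{t\}\times S^1$.

Given positive integers $n_\pm$, compactify $\mathcal C$ to an orbifold $\Sigma$ using the uniformizing coordinates

$$\zeta_-=e^{(t+i\varphi)/n_-},\qquad \zeta_+=e^{-(t+i\varphi)/n_+}$$

at the two ends. Smoothness on $\Sigma$ means smoothness in these coordinates. Except in Lemma 7 and Section 6, we take $(n_-,n_+)=(1,n)$ with $n\ge2$.

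A triple $(z,v,\psi)$ is *regular* if $v$ and $\psi$ are smooth on $\Sigma$ and $e^zg_c$ is a smooth orbifold metric. The last condition says that $z\pm2t/n_\pm$ is smooth at $\zeta_\pm=0$. A regular triple is *admissible* if all three functions are even in $\varphi$ and

$$(z,v,\psi)(t,\varphi+\pi)=(z,v,-\psi)(t,\varphi).$$

For $\kappa\in[0,3]$ set

$$E=e^{z-3v}\cosh\kappa\psi,\qquad G=e^{z-2v},\qquad \nu=E+\tfrac12|\nabla v|^2+\tfrac32|\nabla\psi|^2,$$

and consider the system

$$-\Delta z=\nu, \tag{2}$$

$$\Delta v+|\nabla v|^2=E-G, \tag{3}$$

$$\Delta\psi+\nabla v\cdot\nabla\psi=-\tfrac\kappa3E\tanh\kappa\psi. \tag{4}$$

The system has the same form in any conformal coordinate, provided $e^z$ denotes the conformal factor of $e^zg_c$ in that coordinate.

For a regular solution, $\bar z'$ decreases strictly from $2/n_-$ to $-2/n_+$. We remove the freedom to translate in $t$ by calling a solution *normalized* if $\bar z'(0)=0$.

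To balance this extra condition we introduce a multiplier, which vanishes by an identity of Kazdan–Warner type. Let $s=s(t)$ be smooth on $\Sigma$ with $s'>0$. For $\ell\in\mathbb R$ consider

$$\Delta v+|\nabla v|^2=E-(1+\ell s)G. \tag{5}$$

**Lemma 1.** *If a regular triple solves (2), (4) and (5), then $\ell=0$ and*

$$T:=D^2v-Dz\,Dv+\tfrac32(Dv)^2+\tfrac32(D\psi)^2=0.$$

*Proof.* Put $G_\ell=(1+\ell s)G$. Using (2) and the derivative of (5),

$$\bar DT=D(E-G_\ell)-\bar Dv\,D^2v+(2Dv-Dz)\Delta v+\nu\,Dv+3D\psi\,\Delta\psi.$$

Now substitute (4), (5) and

$$DE=(Dz-3Dv+\kappa\tanh(\kappa\psi)D\psi)E,\qquad DG_\ell=(Dz-2Dv)G_\ell+\ell s'G.$$

The terms containing $E$ cancel, as do those containing $G_\ell$. What remains is $\bar DT=-\bar Dv\,T-\ell s'G$, that is,

$$\bar D(e^vT)=-\ell s'e^vG. \tag{6}$$

By regularity, $e^vT\to0$ at both ends. Integrating (6) over $\mathcal C$ gives $\ell=0$. Then $e^vT$ is holomorphic and tends to zero at both ends, so it vanishes. ∎

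With $w=e^{-z+3v/2}$, the equation $T=0$ reads

$$D(w\,Dv)=-\tfrac32\,w\,(D\psi)^2. \tag{7}$$

**Proposition 2.** *A regular solution of (2)–(4) with $\kappa=3$ determines a smooth non-gradient solution of (1) on $S^3$, invariant under the action in Theorem A.*

*Proof.* The function $\zeta_-=w_2/w_1^n$ identifies the orbifold $S^3/S^1$ with $\Sigma$. Put

$$g_B=e^{z-v-\psi}g_c,\qquad f=e^{-v-2\psi},\qquad \gamma=v-\psi.$$

Let $K_0$ generate the action, and let $\eta_0$ be the standard contact form divided by its value on $K_0$. Then $d\eta_0$ is an area form on $\Sigma$. Hence $f\operatorname{vol}_B=a\,d\eta_0+d\beta$ for a constant $a\neq0$ and a smooth one-form $\beta$ on $\Sigma$. Set $\eta=a\eta_0+\beta$ and $K=K_0/a$, so that $\eta(K)=1$ and $d\eta=f\operatorname{vol}_B$. Define smooth tensors on $S^3$ by

$$g=g_B+e^{2\psi}\eta^2,\qquad X^\flat=e^{-\gamma}K^\flat-d\gamma. \tag{8}$$

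The field $K$ is Killing. Since $X^\flat(K)>0$ along the closed orbits of $K$, the field $X$ is not a gradient.

For the data (8), equation (1) becomes

$$\operatorname{Ric}=\tfrac12e^{-2\gamma}K^\flat\otimes K^\flat+\operatorname{Hess}_g\gamma+\tfrac12d\gamma^2.$$

We split this using the standard Kaluza–Klein curvature formulas. The mixed components say that the weighted twist $e^\gamma*(K^\flat\wedge dK^\flat)=e^{\gamma+3\psi}f$ is constant (compare [CL, (3.5)]). This holds by our choice of $f$. The vertical and horizontal components are

$$-\Delta_B\psi-|d\psi|_B^2+\tfrac12e^{2\psi}f^2=\tfrac12e^{2\psi-2\gamma}+\langle d\psi,d\gamma\rangle_B,$$

$$\big(k_B-\tfrac12e^{2\psi}f^2\big)g_B-\operatorname{Hess}_B\psi-d\psi^2=\operatorname{Hess}_B\gamma+\tfrac12d\gamma^2,$$

where $k_B$ is the Gauss curvature of $g_B$.

The vertical equation is $\Delta\psi+\nabla v\cdot\nabla\psi=-e^{z-3v}\sinh3\psi$, which is (4). The trace of the horizontal equation is

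$$-\Delta(z-v-\psi)-e^{z-3v-3\psi}=\Delta v+|\nabla\psi|^2+\tfrac12|\nabla v-\nabla\psi|^2,$$

which, given (4), is (2). Its trace-free part is

$$D^2v-D(z-v-\psi)\,Dv+(D\psi)^2+\tfrac12(Dv-D\psi)^2=0.$$

This is $T=0$, which holds by Lemma 1. ∎

**Proposition 3.** *If the solution in Proposition 2 is admissible and $\psi\not\equiv0$, then the Killing algebra of $g$ is $\mathbb RK$.*

*Proof.* Let $Z$ be a Killing field commuting with $K$. It preserves $|K|=e^\psi$, $g_B$ and $f$, and hence also $v$. So it projects to a Killing field $Z_B$ of $e^zg_c$ with $Z_B\psi=0$.

The flow of $Z_B$ fixes the cone point and acts conformally on its complement, the plane with coordinate $\zeta=\zeta_-$. Thus $Z_B$ is the real part of $(\alpha\zeta+\beta)\partial_\zeta$. The map $\zeta\mapsto-\zeta$ is an isometry of $e^zg_c$, so the real parts of $\alpha\zeta\partial_\zeta$ and $\beta\partial_\zeta$ are separately Killing. Finite area forces $\beta=0$ and $\operatorname{Re}\alpha=0$. Hence $Z_B$ is a multiple of $\partial_\varphi$.

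Since $\psi(t,\varphi+\pi)=-\psi(t,\varphi)$ and $\psi\not\equiv0$, this multiple is zero. So $Z=hK$ for a function $h$, and the Killing equation makes $h$ constant.

The Killing algebra is therefore compact of rank one, so it is $\mathbb RK$ or $\mathfrak{su}(2)$. Suppose it is $\mathfrak{su}(2)$. Every nonzero Killing field is then conjugate to a multiple of $K$, so it has no zeros. The identity component of the isometry group thus acts transitively with finite stabilizers. As $S^3$ is simply connected, the stabilizers are trivial. This contradicts the $\mathbb Z_n$ isotropy of the circle action. ∎

It remains to find an admissible solution with $\kappa=3$ and $\psi\not\equiv0$.

## 3. The axisymmetric solution

Let $\delta=1-n^{-1/2}$, and define $s:\mathbb R\to(0,1)$ by

$$s'=2s(1-s)(1-\delta s)^2,\qquad s(0)=\frac1{2-\delta}.$$

Separation of variables shows that $s$ is an analytic function of $|\zeta_-|^2$ with a simple zero near one end. The same holds for $1-s$ and $|\zeta_+|^2$ near the other. We use this $s$ in (5). Put

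$$\omega=(1-\delta s)^{-2},\qquad e^{v_0}=n^{-1/2}\omega,\qquad e^{z_0}=8n^{-3/2}s(1-s)\,\omega.$$

For the triple $(z_0,v_0,0)$ one computes

$$E_0=4(1-\delta s)^2s',\qquad G_0=4(1-\delta)s',$$

$$z_0'=2(1-\delta s)\big(1-(2-\delta)s\big),\qquad v_0'=4\delta s(1-s)(1-\delta s).$$

Substitution shows that it is a normalized admissible solution for every $\kappa$.

**Lemma 4.**

(a) *The triple $(z_0,v_0,0)$ is the only normalized admissible solution with $\psi=0$.*

(b) *Linearize (2), (5) and the condition $\bar z'(0)=0$ at this solution and $\ell=0$. The only solution $(\dot z,\dot v,\dot\ell)$ with $\dot z,\dot v$ smooth on $\Sigma$, even and $\pi$-periodic in $\varphi$, is zero.*

*Proof.* (a) By (7), $Q=w\,Dv$ is antiholomorphic. In each chart $\zeta_\pm$, the function $v$ is invariant under a nontrivial rotation. Hence $Dv=O(|\zeta_\pm|^2)$, while $w=O(|\zeta_\pm|^{-2})$. So $Q$ is bounded and equals a constant $q$. This constant is real because $v$ is even in $\varphi$, and therefore $v_\varphi=0$.

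Suppose $q=0$. Then $v$ is constant, (3) gives $v=0$, and $-\Delta z=e^z$. The function $D^2z-\frac12(Dz)^2$ is then holomorphic and bounded, hence constant. But its limits at the ends are $-2$ and $-2/n^2$, a contradiction.

So $q\ne0$, the function $z$ is independent of $\varphi$, and $b=e^{v/2}$ is strictly monotone, with

$$q=2e^{-z}b^2b',\qquad (b^2)''=e^z(b^{-4}-b^{-2}).$$

It follows that $\Lambda=b+b^{-1}+qbb'$ is constant, and then that

$$qb^2b'=\Lambda b-b^2-1=\tfrac12q^2e^z,\qquad qb^2z'=\Lambda-2b. \tag{9}$$

Let $b_\pm$ be the limits of $b$ as $t\to\pm\infty$. They are distinct roots of $b^2-\Lambda b+1$. Since $z'\to2$ and $z'\to-2/n$ at the two ends, (9) gives

$$b_+b_-=1,\qquad \Lambda=b_++b_-,\qquad 2qb_-^2=b_+-b_-=\tfrac2nqb_+^2. \tag{10}$$

Thus $b_\pm=n^{\pm1/4}$, and $q$ and $\Lambda$ are determined. By (9), the solution is unique up to translation.

(b) The identities above follow from the equations by differentiation and algebra, dividing only by quantities that are nonzero at $(z_0,v_0)$. They may therefore be linearized.

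The linearization of (6) gives $\dot\ell=0$ and $\dot T=0$. Hence

$$\dot Q=w\,D\dot v+q\big(\tfrac32\dot v-\dot z\big)$$

is antiholomorphic and bounded, so it is a real constant $\dot q$. Its imaginary part gives $\dot v_\varphi=0$, and its real part then gives $\dot z_\varphi=0$. Consequently $\dot\Lambda$ is constant and the linearization of (9) holds.

Since $\dot b'$ and $\dot z'$ tend to zero at both ends, and $b_+\neq b_-$, the linearization of (10) holds as well. It gives both $\dot b_+/b_+=-\dot b_-/b_-$ and $\dot b_+/b_+=\dot b_-/b_-$. Hence $\dot b_\pm=\dot q=\dot\Lambda=0$.

Now (9) shows that $(\dot z,\dot v)$ is a multiple of $(z_0',v_0')$. Since $z_0''(0)<0$, the normalization makes this multiple zero. ∎

The linearization of (4) is the following eigenvalue equation, with $\mu=\kappa^2/3$:

$$-\Delta f-\nabla v_0\cdot\nabla f=\mu E_0f. \tag{11}$$

**Lemma 5.** *Let $2\le n\le10$. Consider (11) on smooth functions on $\Sigma$ that are even in $\varphi$ and change sign under $\varphi\mapsto\varphi+\pi$. Counted with multiplicity, exactly one eigenvalue satisfies $\mu\le3$, and it lies in $(0,3)$.*

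*Proof.* The problem is self-adjoint for the weight $\omega E_0$, and it is positive on this class. Separate variables as $f=h\cos k\varphi$, with $k$ odd. Define $\tau$ by $s=\frac12(1+\tanh\tau)$, so that $\partial_\tau=\omega\,\partial_t$. Then (11) becomes

$$-h_{\tau\tau}+k^2\omega^2h=2\mu\operatorname{sech}^2\!\tau\;h,\qquad h\in H^1(\mathbb R).$$

Conversely, such an $h$ gives a finite-energy solution on $\Sigma$, which is smooth by elliptic regularity.

With $\omega$ replaced by $1$, this is the associated Legendre equation, whose eigenvalues are $2\mu=l(l+1)$ for $l=k,k+1,\dots$. Since $\omega>1$, the min–max principle shows that each of our eigenvalues is strictly larger than its Legendre counterpart. So all of them exceed $3$, except possibly the lowest one with $k=1$.

For that one, use the test function $h=s^{1/3}(1-s)^{5/3}$. The normalized measure $h^2d\tau$ is the beta distribution in $s$ with parameters $(\frac23,\frac{10}3)$. Its averages satisfy

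$$\langle s\rangle=\tfrac16,\qquad \langle s^2\rangle=\tfrac1{18},\qquad \langle(1-\delta s)^{-4}\rangle=(1-\delta)^{-2/3}=n^{1/3}.$$

The last formula is Euler's integral for ${}_2F_1(4,\frac23;4;\delta)$. Since $h_\tau/h=\frac23-4s$ and $\operatorname{sech}^2\tau=4s(1-s)$,

$$\frac{\int(h_\tau^2+\omega^2h^2-6\operatorname{sech}^2\!\tau\,h^2)\,d\tau}{\int h^2d\tau}=\frac49+n^{1/3}-\frac{24}9=n^{1/3}-\frac{20}9.$$

This is negative, because $n\le10<8000/729$. ∎

## 4. A priori estimates

We first record a local regularity statement.

**Lemma 6.** *Let $(z,v,\psi)$ be a smooth solution of (2)–(4), with $\kappa\in[0,3]$, on a fixed flat disc or finite cylinder. Let $\tilde z,\tilde v,\tilde\psi$ differ from $z,v,\psi$ by constants, and let $1<p<2$. Then a bound on*

$$\|\tilde z\|_{L^1}+\|\tilde v\|_{H^1}+\|\tilde\psi\|_{H^1}+\|E\|_{L^p}+\|G\|_{L^p}$$

*implies interior $C^k$ bounds on $\tilde z,\tilde v,\tilde\psi,E,G$ for every $k$.*

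*Proof.* We shrink the domain at each step. By Trudinger's inequality, $e^{\pm\tilde v}$ is bounded in $L^r$ for every finite $r$. By (3),

$$\Delta e^{\tilde v}=(E-G)e^{\tilde v},\qquad \Delta e^{-\tilde v}\ge(G-E)e^{-\tilde v}.$$

The right sides are bounded in $L^r$ for $1<r<p$. The local maximum estimate for subsolutions therefore bounds $|\tilde v|$.

Then $e^{\tilde v}$ is bounded in $W^{2,p}$, so $\nabla v$ is bounded in $L^{p^*}$, where $1/p^*=1/p-1/2$. Equation (4) now bounds $\tilde\psi$ in $W^{2,p}$. Since $p^*>2p$, equation (2) bounds $\tilde z$ in $W^{2,p}$.

In particular $\log E$ and $\log G$ have bounded oscillation, so $E$ and $G$ are bounded. All three Laplacians are now bounded by $C(1+|\nabla v|^2+|\nabla\psi|^2)$. An $L^r$ gradient bound with $2<r<4$ therefore improves to an $L^{2r/(4-r)}$ bound. Finitely many iterations give $C^{1,\alpha}$ bounds, and Schauder estimates finish the proof. ∎

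For any regular solution, integrating (2), (3), and $e^v$ times (3) gives

$$\int\nu=4\pi\Big(\frac1{n_-}+\frac1{n_+}\Big),\qquad \int G\le\int E,\qquad \int e^vE=\int e^vG. \tag{12}$$

**Lemma 7.** *Let $(z,v,\psi)$ be a regular solution with $\kappa\in[0,3]$ and arbitrary $n_\pm$. Suppose that $z$ has period $2\pi/j$ in $\varphi$, where $j\in\{1,2\}$, and that $\int\nu\le3\pi j$. Then for every $t_0$ the functions*

$$\tilde z=z-\bar z(t_0),\qquad \tilde v=v-\bar v(t_0),\qquad \tilde\psi=\psi-\bar\psi(t_0),\qquad E,\qquad G$$

*are bounded in $C^k(\{|t-t_0|\le1\})$ by constants depending only on $k$.*

*Proof.* We use the Jensen argument of Brezis and Merle [BM]. On the quotient cylinder of circumference $2\pi/j$, the measure $\nu$ has mass $\nu_0\le3\pi$. The function $z-\bar z$ is bounded and has zero circle means, so on this quotient

$$z-\bar z=H*\nu,\qquad H(t,\varphi)=-\frac1{2\pi}\log\big|1-e^{j(-|t|+i\varphi)}\big|.$$

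As $H$ is bounded below, so is $z-\bar z$. Jensen's inequality gives

$$e^{\frac54(z-\bar z)}\le e^{\frac54\nu_0H}*(\nu/\nu_0).$$

The kernel on the right is bounded at infinity and has a singularity of order at most $\frac54\cdot\frac32<2$. Also $|\bar z'|\le2$. Hence, on $U=\{|t-t_0|<2\}$, the function $e^{\tilde z}$ is bounded in $L^{5/4}$ and $\tilde z$ is bounded in $L^1$.

The bound on $\int\nu$ and Poincaré's inequality bound $\tilde v$ and $\tilde\psi$ in $H^1(U)$. On $U$, the function $E$ is a positive constant times a function lying between $e^{\tilde z-3\tilde v-3|\tilde\psi|}$ and $e^{\tilde z-3\tilde v+3|\tilde\psi|}$. By the Trudinger and Hölder inequalities, this second factor is bounded in $L^{6/5}(U)$. By Jensen's inequality, its integral is bounded below. Since $\int E\le6\pi$, the constant factor is bounded above.

Thus $E$ is bounded in $L^{6/5}(U)$. By (12), the same argument applies to $G$. Now apply Lemma 6. ∎

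**Proposition 8.** *Fix $n\ge2$. For normalized admissible solutions with $\kappa\in[0,3]$, the functions $z-z_0$, $v$ and $\psi$ are uniformly bounded in $C^k(\Sigma)$ for every $k$.*

*Proof.* Constants $c,C>0$ depend only on $n$. We write $A\asymp B$ for $cB\le A\le CB$.

By (12), $\int\nu=4\pi(1+1/n)\le6\pi$, so Lemma 7 applies with $j=2$. Since $\bar\psi=0$, we have $|\psi|\le C$. Put

$$\rho(t)=e^{\bar z(t)-3\bar v(t)}.$$

Lemma 7 and the bound on $\int\nu$ give

$$E\asymp\rho\le C,\qquad |(\log\rho)'|\le C,\qquad \int_{\mathbb R}\rho\,dt\le C, \tag{13}$$

$$|\bar v(t)-\bar v(t')|\le C|t-t'|^{1/2}, \tag{14}$$

$$\int z_\varphi^2\le\int|\nabla(z-\bar z)|^2=\int(z-\bar z)\,\nu\le C. \tag{15}$$

We must exclude a long neck around $t=0$ that carries almost no curvature. This amounts to proving $\rho(0)\ge c$.

**Step 1: $\rho\ge c$ somewhere on each side of $0$.**

Let $\chi(t)\in[0,1]$ be a Lipschitz cutoff, constant near each end. Multiply (3) by $\chi$ and (4) by $\chi\psi$, and integrate by parts. With

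$$\sigma=\int\chi E+\|\chi'\|_{L^2},$$

the bounds on $\psi$ and $\int\nu$ give

$$\int\chi|\nabla v|^2\le C\sigma,\qquad \int\chi|\nabla\psi|^2\le C(\sigma+\sigma^{1/2}). \tag{16}$$

Define $t_-<0<t_+$ by $\bar z'(t_-)=1$ and $\bar z'(t_+)=-1/n$. Take $\chi=1$ for $t\le t_-$, decreasing linearly to $0$ at $t_-+R$. Then $\int\chi\nu\ge2\pi$, so (16) forces $\sigma\ge c$.

For $t\le t_-$, concavity of $\bar z$ and (14) give

$$\rho(t)\le\rho(t_-)\exp\big(-|t-t_-|+C|t-t_-|^{1/2}\big).$$

With (13), this yields $\sigma\le C_R\,\rho(t_-)+CR^{-1/2}$. Fixing $R$ large gives $\rho(t_-)\ge c$. The same argument at the other end gives $\rho(t_+)\ge c$.

**Step 2: $\psi$ decays exponentially along a neck.**

We can fix $R$ large, and then $\varepsilon>0$ small, both depending only on $n$, with the following property. If $\rho\le\varepsilon$ on $[t-R,t+R]$, then

$$|\nabla v|\le\tfrac14\quad\text{and}\quad E\le\tfrac1{12}\qquad\text{on }\{t\}\times S^1. \tag{17}$$

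Indeed, (16) bounds the integral of $|\nabla v|^2$ over $[t-1,t+1]\times S^1$ by $C(R\varepsilon+R^{-1/2})$, and $\nabla v$ is uniformly Lipschitz by Lemma 7. We also take $\varepsilon$ smaller than the lower bound from Step 1.

If $\rho(0)\ge\varepsilon$, go to Step 4. Otherwise let $(t_1,t_2)$ be the maximal interval containing $0$ on which $\rho<\varepsilon$. It is bounded by Step 1, and $\rho(t_1)=\rho(t_2)=\varepsilon$.

On $[t_1+R,t_2-R]$, equations (4) and (17) give $|\Delta\psi|\le\frac14(|\nabla\psi|+|\psi|)$. Let $Y=\overline{\psi^2}$. Wirtinger's inequality gives $Y\le\overline{|\nabla\psi|^2}$, so on this interval

$$Y''=2\,\overline{|\nabla\psi|^2}+2\,\overline{\psi\Delta\psi}\ \ge\ \overline{|\nabla\psi|^2}\ \ge\ Y.$$

Apply the maximum principle to $Y$. Then apply interior estimates to (4), viewed as a linear equation for $\psi$ with bounded coefficients. We obtain

$$|\nabla\psi|^2\le Ce^{-\min(t-t_1,\;t_2-t)}\qquad(t_1\le t\le t_2). \tag{18}$$

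We also have

$$|\bar z(t)-\bar z(t_1)|\le C(t-t_1)^{1/2}\qquad(t_1\le t\le t_2). \tag{19}$$

The upper bound follows from $\rho(t)\le\rho(t_1)$ and (14). For the lower bound, $\rho(t_1)=\rho(t_2)$ and (14) give $\bar z(t_2)-\bar z(t_1)\ge-C(t_2-t_1)^{1/2}$. Concavity then gives

$$\bar z(t)-\bar z(t_1)\ge-C(t-t_1)(t_2-t_1)^{-1/2}\ge-C(t-t_1)^{1/2}.$$

The analogue of (19) based at $t_2$ holds for the same reason.

**Step 3: $\rho(0)\ge c$.**

Recall that $w=e^{-z+3v/2}$, and put $J=\overline{w\,v_t}$. Averaging the real part of (7) gives

$$J'=\tfrac32\,\overline{w\,(\psi_\varphi^2-\psi_t^2)}.$$

Let $t_*=(t_1+t_2)/2$, and suppose first that $J(t_*)\le0$. Lemma 7 gives $w\asymp\bar w$. By (14) and (19),

$$\bar w(t')/\bar w(t)\le Ce^{C\sqrt{t'-t_1}}\qquad(t_1\le t\le t'\le t_*).$$

Integrating $J'$ from $t$ to $t_*$ and using (18), we find for $t\in[t_1,t_*]$ that

$$\frac{J(t)}{\bar w(t)}\le C\int_t^\infty e^{C\sqrt{t'-t_1}-(t'-t_1)}dt'\le Ce^{-(t-t_1)/2}.$$

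On each circle, $|w/\bar w-1|\le C\,\overline{|z_\varphi|+|v_\varphi|}$. Therefore

$$\bar v'=\frac J{\bar w}-\overline{\Big(\frac w{\bar w}-1\Big)v_t}\ \le\ Ce^{-(t-t_1)/2}+C\,\overline{z_\varphi^2+|\nabla v|^2}.$$

By (12) and (15), the right side has bounded integral. So $\bar v(t)\le\bar v(t_1)+C$ on $[t_1,t_*]$.

Since $\bar z$ increases for $t\le0$, it follows that $\rho\ge c\varepsilon$ on $[t_1,\min(0,t_*)]$. This interval has length at least $|t_1|/2$. As $\int\rho\,dt\le C$, we get $|t_1|\le C$.

If $J(t_*)>0$, the same argument with $t$ reversed gives $t_2\le C$. In either case, the Lipschitz bound on $\log\rho$ gives $\rho(0)\ge c$.

**Step 4: conclusion.**

We now have $\rho(0)\asymp1$. Hence $\bar z''\le-c$ on $[-1,1]$, and concavity gives

$$\bar z(t)\le\bar z(0)+C-c|t|.$$

Together with (14) and Lemma 7, this yields

$$\int e^vE\asymp e^{\bar z(0)-2\bar v(0)},\qquad \int e^vG\asymp e^{\bar z(0)-\bar v(0)}.$$

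These two integrals are equal by (12), so $|\bar v(0)|\le C$. Then $\rho(0)\asymp1$ gives $|\bar z(0)|\le C$. Consequently

$$E+G\le Ce^{-c|t|},\qquad |z|+|v|\le C(1+|t|).$$

Pass to the discs $|\zeta_\pm|<2$. In these coordinates, the new $E$ and $G$ are at most $C|\zeta_\pm|^{c-2}$, so they are bounded in $L^p$ for some $p>1$. The logarithm of the conformal factor, $v$ and $\psi$ are bounded by $C(1+|\log|\zeta_\pm||)$. The Dirichlet integrals of $v$ and $\psi$ are bounded by (12) and conformal invariance. Lemma 6, applied on both discs, completes the proof. ∎

## 5. Proof of Theorem A

Fix $2\le n\le10$ and $\alpha\in(0,1)$. Let $\mathcal B$ be the Banach space of all

$$(u,v,\psi,\ell)\in C^{1,\alpha}(\Sigma)^3\times\mathbb R$$

such that $(u,v,\psi)$ has the symmetries of an admissible triple. Write $z=z_0+u$, and set

$$\Delta_0=e^{-z_0}\Delta,\qquad L=-e^{-z_0}(\Delta+\nabla v_0\cdot\nabla).$$

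These are elliptic operators with smooth coefficients on the compact orbifold $\Sigma$. The operator $L$ is self-adjoint for the weight $e^{z_0+v_0}$, and its kernel consists of the constants. It is therefore invertible on functions that change sign under the half-turn.

Put

$$\begin{aligned}
N_1&=e^{-z_0}\big(\Delta z_0+\nu\big),\\
N_2&=e^{-z_0}\big(|\nabla v|^2-E+(1+\ell s)G\big),\\
N_3&=e^{-z_0}\big(\nabla(v-v_0)\cdot\nabla\psi+\tfrac\kappa3E\tanh\kappa\psi\big),
\end{aligned}$$

and define

$$\Phi_\kappa(u,v,\psi,\ell)=\Big((1-\Delta_0)^{-1}(u+N_1),\ (1-\Delta_0)^{-1}(v+N_2),\ L^{-1}N_3,\ \ell+\bar z'(0)\Big).$$

The $N_i$ have the required symmetries and are bounded in $C^{0,\alpha}(\Sigma)$ on bounded sets. By Schauder estimates, $\Phi:[0,3]\times\mathcal B\to\mathcal B$ is smooth and compact on bounded sets.

Fixed points of $\Phi_\kappa$ are smooth, and are exactly the normalized admissible solutions of (2), (4) and (5). By Lemma 1 they have $\ell=0$. By Proposition 8 they all lie in one open ball $B\subset\mathcal B$. Hence the Leray–Schauder degree $\deg(I-\Phi_\kappa,B,0)$ is independent of $\kappa\in[0,3]$.

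We use the index formula [De, Ch. 2]. If $I-\Phi_\kappa'(x)$ is invertible at a fixed point $x$, then $x$ is isolated and has index $(-1)^\beta$. Here $\beta$ is the total algebraic multiplicity of the eigenvalues of $\Phi_\kappa'(x)$ in $(1,\infty)$.

The point $x_0=(0,v_0,0,0)$ is fixed for all $\kappa$, and $\Phi'_\kappa(x_0)$ is block diagonal.

- The $(u,v,\ell)$ block does not depend on $\kappa$. By Lemma 4(b), it does not have $1$ as an eigenvalue. Let $\iota=\pm1$ be its contribution to the index.
- The $\psi$ block is $f\mapsto\frac{\kappa^2}3L^{-1}(e^{-z_0}E_0f)$. It is symmetric for the weight $\omega E_0$. Its nonzero eigenvalues are $\kappa^2/(3\mu)$, with $\mu$ an eigenvalue of (11).

At $\kappa=0$, equation (4) says $\operatorname{div}(e^v\nabla\psi)=0$. So $\psi$ is constant, and hence zero. By Lemma 4(a), $x_0$ is the only fixed point. The $\psi$ block vanishes, so the degree equals $\iota$.

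At $\kappa=3$, Lemma 5 shows that the $\psi$ block has exactly one eigenvalue greater than $1$, which is simple, and no eigenvalue equal to $1$. So $x_0$ has index $-\iota$.

The total degree is still $\iota$, so $\Phi_3$ has another fixed point. By Lemma 4(a), it has $\psi\not\equiv0$. Propositions 2 and 3 now give Theorem A. ∎

## 6. Proof of Theorem B

The quotient by the circle action is a two-sphere with cone points of orders $n_\pm$. By uniformization it is conformal to $\Sigma$. By the results of [DL] quoted in Section 1, $(g,X)$ has the form (8), with $e^\gamma=\Gamma$, $e^\psi=|K|$ and $d\eta=f\operatorname{vol}_B$ for some function $f$.

As in Proposition 2, $P=e^{\gamma+3\psi}f$ is constant. It is nonzero, since otherwise $\eta$ would be a closed, non-exact one-form on $S^3$. Also $A=\Delta_g\Gamma-|K|^2/\Gamma$ is a negative constant.

The rescaling $\Gamma\mapsto a\Gamma$, $g\mapsto l^2g$, with $X^\flat$ fixed, preserves (1). It sends $(P,A)$ to $(a^3l^{-3}P,\ al^{-2}A)$. After choosing an orientation, we may therefore assume $P=1$ and $A=-1$.

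Define $v=\gamma+\psi$, and define $z$ by $g_B=e^{z-v-\psi}g_c$. The computation in Proposition 2 gives (2) and (4) with $\kappa=3$. The equation $A=-1$ reads

$$\Delta\gamma+\nabla v\cdot\nabla\gamma=e^{z-3v+3\psi}-G,$$

and adding (4) gives (3). So $(z,v,\psi)$ is a regular solution.

By (12), $\int G\le\int\nu\le8\pi/N$. For $N\ge3$, Lemma 7 applies with $j=1$, so $\nu$ and $G$ are Lipschitz with a universal constant. They are nonnegative and have small integrals. Hence $\sup(\nu+G)\le\varepsilon_N$, where $\varepsilon_N\to0$ as $N\to\infty$.

Let $W=(z_\varphi,v_\varphi,\psi_\varphi)$. For large $N$, differentiating (2)–(4) in $\varphi$ gives

$$|\Delta W|\le C\varepsilon_N^{1/2}\big(|W|+|\nabla W|\big)$$

with $C$ universal. The function $W$ decays exponentially at both ends and has zero mean on each circle. Integration by parts and Wirtinger's inequality give

$$\int|\nabla W|^2\le2C\varepsilon_N^{1/2}\int|\nabla W|^2.$$

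So $W=0$ once $N$ is large enough.

Thus $\partial_\varphi$ preserves $g_B$, $\psi$, $\gamma$ and $d\eta$. Since $H^1(\Sigma;\mathbb R)=0$, we can write $\iota_{\partial_\varphi}d\eta=-dh$ with $h$ smooth on $\Sigma$. The horizontal lift of $\partial_\varphi$ plus $hK$ preserves $\eta$. It therefore preserves $g$ and $X$, commutes with $K$, and is not a multiple of $K$. The closure of the group generated by the two fields is a torus of dimension at least two. ∎

## References

[BM] H. Brezis and F. Merle, *Uniform estimates and blow-up behavior for solutions of $-\Delta u=V(x)e^u$ in two dimensions*, Comm. Partial Differential Equations 16 (1991), 1223–1253.

[CC] A. de Carvalho and W. O. Costa-Filho, *Integral identities and rigidity of generalized $m$-quasi-Einstein manifolds*, arXiv:2609.11820.

[CD] A. Colling and M. Dunajski, *Quasi-Einstein structures and Hitchin's equations*, arXiv:2504.18475.

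[CL] A. Colling and J. Liu, *Charged and rotating near-horizon geometries in five dimensions*, arXiv:2606.26263.

[De] K. Deimling, *Nonlinear Functional Analysis*, Springer, 1985.

[DL] M. Dunajski and J. Lucietti, *Intrinsic rigidity of extremal horizons*, J. Differential Geom.; arXiv:2306.17512.

[HI] S. Hollands and A. Ishibashi, *All vacuum near-horizon geometries in $D$ dimensions with $(D-3)$ commuting rotational symmetries*, Ann. Henri Poincaré 10 (2010), 1537–1557; arXiv:0909.3462.

[Ka] U. Kayani, *A second rotational Killing field on gauged $D=5$ vector-multiplet horizons, and a no-go for varying-moduli black rings*, arXiv:2608.22509.

[KL1] H. K. Kunduri and J. Lucietti, *A classification of near-horizon geometries of extremal vacuum black holes*, J. Math. Phys. 50 (2009), 082502; arXiv:0806.2051.

[KL2] H. K. Kunduri and J. Lucietti, *An infinite class of extremal horizons in higher dimensions*, arXiv:1002.4656.

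[KL3] H. K. Kunduri and J. Lucietti, *Classification of near-horizon geometries of extremal black holes*, Living Rev. Relativ. 16 (2013), 8; arXiv:1306.2517.
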